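\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cen}{\mathfrak Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\GC}{\mathbf{GC}}
\newcommand{\Ger}{\mathbf{Ger}}
\newcommand{\Graphs}{\mathbf{Graphs}}
\newcommand{\Gal}{\mathrm{Gal}(\bar\Q/\Q)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{Itheorem}{Theorem}
\renewcommand{\theItheorem}{\Alph{Itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
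\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Derived centers and the action of the absolute Galois group\\ on noncommutative deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In characteristic 0, the motivic Galois group acts on deformation quantizations through the pro-unipotent Grothendieck--Teichm\"uller group, as Kontsevich predicted. This action is built from the formality of the little disks operad, which fails in positive characteristic. We show that it nevertheless has an integral form: the absolute Galois group of $\Q$ acts on the noncommutative deformations of a polynomial ring over every Artin local ring of positive residue characteristic $p$.

The Galois conjugate of an algebra is characterized by its derived center. Complex conjugation sends an algebra to its opposite, and the parameter of the quantum plane is raised to the power of the cyclotomic character. After inverting $p$ we recover Kontsevich's graph flows. Finally, the pro-$p$ Grothendieck--Teichm\"uller group acts faithfully on graded deformations over finite dg rings. The Galois group therefore acts on these deformations with the same kernel as on the pro-$p$ fundamental group of $\mathbb P^1-\{0,1,\infty\}$.
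\end{abstract}

\tableofcontents

\section{Introduction}

The associative products close to a given commutative product form a moduli space, and one can ask for the symmetries of this space. Apart from changes of variables, only one is visible from the definitions, namely the passage from an algebra to its opposite. Individual families suggest that there are many more. The quantum plane
\[
A_q=R\langle x,y\rangle/(yx-qxy)
\]
has opposite $A_{q^{-1}}$. If $R$ is an Artin local ring of residue characteristic $p$ and $q$ reduces to $1$, then $A_{q^\lambda}$ makes sense for every $\lambda\in\Z_p^\times$. This paper constructs operations of this kind on all deformations of a polynomial ring.

In characteristic 0, such operations are well understood. M. Kontsevich \cite{Ko3} identified deformations with formal Poisson structures. These can be rescaled, and they can be moved along the flows attached to cocycles in his graph complex \cite{Ko2}. D. Tamarkin \cite{Ta1} gave a second proof of this identification, using the action of the little disks operad $\E_2$ on Hochschild cochains. In \cite{Ko4}, Kontsevich conjectured that the Grothendieck--Teichm\"uller group of V. Drinfeld \cite{Dr}, and with it the motivic Galois group, is the symmetry group of deformation quantization. T. Willwacher \cite{Wi1} then identified the Grothendieck--Teichm\"uller Lie algebra with graph cohomology in degree 0. The resulting action is studied in \cite{DP} for affine space and in \cite{DRW} for smooth varieties. By the recent proof of the Deligne--Drinfeld conjecture \cite{OAI,Wi2}, the group acting here is exactly the motivic Galois group of mixed Tate motives over $\Z$.

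The $\E_2$-structure itself requires no choices. The Hochschild complex of $A$ is its derived center $\cen(A)$ in the sense of J. Lurie \cite{HA}. S. Farr \cite{Fa1} showed that this universal structure recovers the Gerstenhaber algebra on cohomology, and related it to deformation theory in \cite{Fa1,Fa2}. The question which motivated \cite{Fa1}, and which is left open there, is what actions on Hochschild cochains can reveal about the Grothendieck--Teichm\"uller group and ultimately about $\Gal$.

The group $\Gal$ does act on the $p$-adic chains of $\E_2$. It does so through the pro-$p$ Grothendieck--Teichm\"uller group $\GT_p$; see the work of G. Horel \cite{Ho1,Ho2}, and \cite{Va} for a geometric construction. But the chain operad is not formal modulo $p$ \cite{BH}, so the route to deformations through Poisson structures is closed. This raises three questions.
\begin{enumerate}
\item Does the absolute Galois group act on noncommutative deformations in positive and mixed characteristic?
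\item How is such an action related to the one in characteristic 0?
\item How much of the Galois group can be recovered from it?
\end{enumerate}

\subsection*{What we do}

We answer these questions for affine space. An element $g\in\GT_p$ turns an $\E_2$-algebra $B$ into a new one, $B^g$, on the same underlying complex. We define the conjugate $A^g$ of a deformation $A$ of $A_0=k[x_1,\dots,x_d]$ by the requirement
\[
\cen(A^g)\simeq\cen(A)^g .
\]
Two facts make this a definition, and neither needs any denominators.

The first is that every deformation of the $\E_2$-algebra $\cen(A_0)$ is the center of a unique deformation of $A_0$. To see this, we regard $A_0$ as an algebra over its own center. Its enveloping algebra in this sense turns out to be Grothendieck's ring of differential operators. In characteristic $p$, the module $A_0$ has projective dimension at most one over that ring, and so the obstruction groups vanish.

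The second is that $\cen(A_0)^g$ is canonically equivalent to $\cen(A_0)$. In characteristic 0 this is Tamarkin's rigidity theorem, which is proved by obstruction theory for homotopy Gerstenhaber algebras. We give a proof over any ring. An $\E_2$-algebra with the same cohomology as $\cen(A_0)$ acts on its own fiber at the origin. This fiber is an exterior algebra, and the universal property of its center provides the equivalence.

Two limitations should be stated. We construct the action only for affine space, although the first fact holds for all smooth affine varieties in characteristic $p$. Also, the deformations which prove faithfulness live over finite dg rings. We do not decide whether ordinary finite rings suffice.

\subsection*{Overview and main results}

Our base rings are \emph{thickenings} of a ring $k$, that is, nilpotent extensions of $k$ by commutative dg rings in non-positive degrees. Every Artin local ring is a thickening of its residue field. Section \ref{s:centers} compares the deformations of an algebra with those of its center.

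\begin{Itheorem}[Theorem \ref{t:center}]
Let $A_0$ be a smooth commutative algebra over a field $k$ of characteristic $p$. Over every thickening of $k$, the assignment $A\mapsto\cen(A)$ is a bijection between equivalence classes of deformations of the associative algebra $A_0$ and of the $\E_2$-algebra $\cen(A_0)$. For graded deformations of a polynomial ring over any commutative ring $k$, it is an equivalence of spaces.
\end{Itheorem}

Section \ref{s:action} constructs the action and computes examples. We write $\chi:\GT_p\to\Z_p^\times$ for the cyclotomic character.

\begin{Itheorem}[Theorem \ref{t:action}, Propositions \ref{p:examples} and \ref{p:plane}]
Let $R$ be an Artin local ring with residue field $k$ of characteristic $p$, or any thickening of $k$. The group $\GT_p$, and hence $\Gal$, acts on the equivalence classes of deformations of $k[x_1,\dots,x_d]$ over $R$. The action is natural in $R$ and satisfies $\cen(A^g)\simeq\cen(A)^g$. Moreover:
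\begin{enumerate}
\item On first order deformations, $g$ acts as multiplication by $\chi(g)$.
\item Complex conjugation sends $A$ to $A^{\mathrm{op}}$.
\item For the quantum plane, $(A_q)^g\cong A_{q^{\chi(g)}}$.
\end{enumerate}
On graded deformations, the action is defined for every $\Z_p$-algebra $k$.
\end{Itheorem}

The last sentence allows us to take $k=\Q_p$. In Section \ref{s:faithful} we use Theorem A to associate a graded deformation $Q(S)$ to each Maurer--Cartan element $S$ of weight zero in polyvector fields.

\begin{Itheorem}[Theorem \ref{t:compare}]
Let $g\in\GT_p$ satisfy $\chi(g)=1$, and let $\gamma$ be the graph cocycle representing it. Over $\Q_p$ we have $Q(S)^g\simeq Q(e^\gamma S)$, where $e^\gamma$ is Kontsevich's flow at time one.
\end{Itheorem}

This comparison leads to the answer to the third question.

\begin{Itheorem}[Theorem \ref{t:faithful}]
For every $g\neq1$ in $\GT_p$ there are an integer $d$, a finite thickening $R$ of $\F_p$, and a graded deformation $A$ of $\F_p[x_1,\dots,x_d]$ over $R$ such that $A^g$ and $A$ are inequivalent as graded $R$-algebras. In particular, an element of $\Gal$ fixes all such deformations if and only if its outer action on the pro-$p$ fundamental group of $\mathbb P^1_{\bar\Q}-\{0,1,\infty\}$ is trivial.
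\end{Itheorem}

The extension of $\Q$ cut out by these deformations is thus the field generated by the higher circular $p$-units of G. Anderson and Y. Ihara \cite{AI}.

\subsection*{Conventions}

Complexes are cochain graded, and tensor products and $\Hom$ are derived. An algebra is a unital $\E_1$-algebra, and $A^e=A\otimes A^{\mathrm{op}}$. Commutative dg rings are regarded as $\E_\infty$-rings.

The word ``graded'' always refers to an additional \emph{weight} grading, which contributes no signs. The ring $k[x_1,\dots,x_d]$ is graded either by $\Z$, with each $x_i$ of weight $1$, or by $\Z^d$. In the second case the \emph{total weight} is the sum of the entries. Base rings have weight $0$. In the graded setting, $\Hom$ and centers are formed in graded complexes, and generation by an object allows shifts of weight.

\section{Deformations of an algebra and of its center}\label{s:centers}

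We treat two situations in parallel.
\begin{itemize}
\item In the \textbf{ungraded case}, $k$ is a field of characteristic $p$ and $A_0$ is a smooth commutative $k$-algebra.
\item In the \textbf{graded case}, $k$ is any commutative ring, $A_0=k[x_1,\dots,x_d]$, and all objects are graded.
\end{itemize}
In both cases we put $B_0=\cen(A_0)$. The main result of the section is Theorem \ref{t:center}.

\subsection{Algebras over an $\E_2$-algebra}

The center $\cen(A)$ is the universal algebra acting on $A$ in the $\infty$-category of algebras. It is an $\E_2$-algebra by Dunn additivity. We use the following properties; see \cite[Sections 5.3.1 and 7.1.2]{HA} and \cite[Sections 3.5 and 4.2]{Fa1}.
\begin{itemize}
\item[(Z1)] If $B$ is an $\E_2$-algebra, then $\LMod_B$ is monoidal, and so is extension of scalars along an $\E_2$-map. A \textbf{$B$-algebra} is an algebra object of $\LMod_B$. A $B$-algebra structure on an algebra $A$ is the same as an $\E_2$-map $B\to\cen(A)$.
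\item[(Z2)] The underlying complex of $\cen(A)$ is $\Hom_{A^e}(A,A)$. Its product is composition, and it acts on $A$ by evaluation.
\item[(Z3)] For an ordinary algebra over a field of characteristic 0, the bracket on $H^*\cen(A)$ is the Gerstenhaber bracket, up to a universal sign. In particular $[\delta,z]=\pm\delta(z)$ for a derivation $\delta$ and a central element $z$.
\end{itemize}
If $A$ is perfect over $A^e$, then by (Z2) its center commutes with base change and with forgetting a grading. For a polynomial ring, the Koszul resolution gives
\begin{equation}\label{e:T}
H^*(B_0)=T:=k[x_1,\dots,x_d]\otimes\Lambda(\xi_1,\dots,\xi_d),\qquad[\xi_i,x_j]=\delta_{ij}.
\end{equation}
Here $\xi_i$ has degree $1$ and weight opposite to that of $x_i$. The formula for the bracket holds over $\Q$ by (Z3), hence over $\Z$, hence over $k$. We write $\mathfrak t\subset T$ for the part of weight $0$ and positive degree. It is a finite free $k$-module.

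\subsection{Thickenings and deformations}

\begin{definition}
A \textbf{thickening} of $k$ is a commutative dg ring $R$ in degrees $\le0$ with a surjection $R\to k$ whose kernel $\m$ is nilpotent. It is \textbf{finite} if it has finitely many elements. We write $\Def_{A_0}(R)$ for the space of $R$-algebras $A$ with an equivalence $A\otimes_Rk\simeq A_0$. The space $\Def_{B_0}(R)$ is defined in the same way using $\E_2$-algebras.
\end{definition}

If $R$ is an ordinary ring, then $\pi_0\Def_{A_0}(R)$ is the usual set of equivalence classes of flat associative deformations.

Every $R$-module $N$ has a finite functorial filtration with quotients
\begin{equation}\label{e:filt}
(N\otimes_Rk)\otimes_k\m^j/\m^{j+1}.
\end{equation}
So $-\otimes_Rk$ detects equivalences, and $N$ is bounded above if $N\otimes_Rk$ is.

Let $I\subset\m$ be a dg ideal with $\m I=0$. The cone $R\oplus I[1]$ is a commutative dg ring quasi-isomorphic to $R/I$, and its quotient by $\m$ is the trivial extension $k\oplus I[1]$. This exhibits $R$ as a homotopy pullback
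\[
R\simeq R/I\times_{k\oplus I[1]}k .
\]
Bounded above modules glue along any homotopy pullback of connective rings whose maps are surjective on $H^0$ \cite[Theorem 16.2.0.2]{SAG}. The gluing is symmetric monoidal, so it applies to algebras over any operad. Each deformation functor $F$ considered below therefore has fiber sequences
\begin{equation}\label{e:fib}
F(R)\to F(R/I)\to F(k\oplus I[1]).
\end{equation}

In particular $F(k\oplus M)\simeq\Omega F(k\oplus M[1])$ for a complex $M$ in degrees $\le0$. Suppose that $F$ classifies the deformations of $A_0$ as an algebra in $\LMod_k$ or in $\LMod_{B_0}$. Then this loop space is the space of derivations $A_0\to A_0\otimes M[1]$. In either monoidal category, derivations are corepresented by the bimodule $L=\mathrm{fib}(A_0\otimes A_0\to A_0)$ \cite[Theorem 7.3.5.1]{HA}. Hence
\begin{equation}\label{e:der}
\pi_iF(k\oplus M)=H^{1-i}\Hom_{\mathrm{bimod}}(L,A_0\otimes M),
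\end{equation}
where in the graded case we take the part of weight $0$. For graded deformations in $\LMod_k$, this reads
\begin{equation}\label{e:tangent}
\pi_i\Def_{A_0}(k\oplus M)=H^{2-i}(\mathfrak t\otimes M).
\end{equation}

\begin{theorem}\label{t:center}
Taking centers defines a natural map $\Def_{A_0}(R)\to\Def_{B_0}(R)$. It is bijective on $\pi_0$ in the ungraded case, and it is an equivalence in the graded case.
\end{theorem}

For the proof we have to understand bimodules over $A_0$ inside $\LMod_{B_0}$.

\subsection{Differential operators as an enveloping algebra}

Let $D\subset\End_k(A_0)$ be Grothendieck's ring of differential operators. In \'etale coordinates it is free over $A_0$ on the divided derivatives $\partial^{(\alpha)}$. The following argument is a cellular approximation in the sense of W. Dwyer and J. Greenlees \cite{DG}.

\begin{proposition}\label{p:D}
The $\infty$-category $\mathcal B$ of $A_0$-bimodules in $\mathcal C=\LMod_{B_0}$ is equivalent to $\LMod_D$, compatibly with underlying complexes. The bimodule $A_0$ corresponds to the standard $D$-module $A_0$.
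\end{proposition}

\begin{proof}
Write $A=A_0$. The forgetful functor $\LMod_A(\mathcal C)\to\LMod_A$ is an equivalence, since both sides are monadic over complexes and have the same free objects. An object $X\in\mathcal C$ acts on $\LMod_A(\mathcal C)$ by tensoring on the right. This action preserves colimits, so it is given by an $A^e$-module $\iota(X)$. We obtain a colimit preserving functor
\[
\iota:\mathcal C\to\LMod_{A^e},\qquad\iota(B_0)=A .
\]
By (Z2), $\iota$ is an equivalence on endomorphisms of the generator $B_0$. Since $A$ is smooth, it is a compact $A^e$-module. So $\iota$ is fully faithful, and its image is the localizing subcategory $\mathcal L$ generated by $A$.

The functor $\mathcal B\to\LMod_A$ which forgets the right action is monadic, and its monad is the action of the object $A\in\mathcal C$. Thus $\mathcal B\simeq\LMod_U$ for an algebra $U$ under $A$. As a map of $A^e$-modules, $A\to U$ is obtained by applying $\iota$ to the unit $B_0\to A$. The object $A\in\mathcal B$ gives a map $U\to\End_k(A)$ of algebras under $A$. Consider
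\[
U\longrightarrow\End_k(A)\longleftarrow D .
\]
For each of these three $A^e$-modules $Y$, the map $A\to Y$ induces
\[
A=H^0(B_0)\to\Hom_{A^e}(A,A)\to\Hom_{A^e}(A,Y).
\]
We claim that this composite is an equivalence. For $Y=U$, the target is $\Hom_{\mathcal C}(B_0,A)=A$ because $\iota$ is fully faithful. For $Y=\End_k(A)$, it is $\Hom_A(A,A)=A$ by adjunction. For $Y=D$, it is computed locally by the Koszul complex of the operators $[-,x_i]$. This complex resolves $A$ because $[\partial^{(\alpha)},x_i]=\partial^{(\alpha-e_i)}$. In each case the composite is the identity of $A$.

Both arrows therefore induce equivalences on $\Hom_{A^e}(X,-)$ for all $X\in\mathcal L$. We have $U\in\mathcal L$. We also have $D\in\mathcal L$, since the quotients of the order filtration are projective $A$-modules. It follows that $U\simeq D$ over $\End_k(A)$. So $U$ is an ordinary ring, and the ring map $U\to\End_k(A)$ is injective with image $D$.
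\end{proof}

\begin{lemma}\label{l:ext}
Let $M$ be a complex of $k$-modules in degrees $\le0$.
\begin{enumerate}
\item In the ungraded case, $\Hom_D(A_0,A_0\otimes M)$ has cohomology in degrees $\le1$.
\item In the graded case, evaluation at $1$ identifies $\Hom_D(A_0,A_0\otimes M)$ with the weight zero part $M$ of $A_0\otimes M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $D$ is the increasing union of the rings $D_n=\End_{A_n}(A_0)$, where $A_n=k\cdot A_0^{p^n}$. Since $A_0$ is a finitely generated projective generator over $A_n$, it is projective over $D_n$. Thus $A_0=\mathrm{colim}_n\,D\otimes_{D_n}A_0$ is a sequential colimit of projective $D$-modules, and has projective dimension at most one.

(2) Let $\Gamma\subset D$ be the span of the $\partial^{(\alpha)}$. Then $D$ is a free right $\Gamma$-module and $A_0=D\otimes_\Gamma k$. The pairing $(\partial,f)\mapsto(\partial f)(0)$ identifies $A_0\otimes M$ with the graded coinduced module $\Hom_k(\Gamma,M)$. Hence $\Hom_D(A_0,A_0\otimes M)=\Hom_\Gamma(k,\Hom_k(\Gamma,M))=M$.
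\end{proof}

\subsection{Recovering a deformation from its center}

\begin{proof}[Proof of Theorem \ref{t:center}]
Let $A$ be a deformation of $A_0$ over $R$. For an $A^e$-module $N$, the quotients \eqref{e:filt} are $A_0^e$-modules, and on these $\Hom_{A^e}(A,-)=\Hom_{A_0^e}(A_0,-)$. So $\Hom_{A^e}(A,-)$ preserves direct sums, and $A$ is perfect over $A^e$. In particular $\cen(A)$ is a deformation of $B_0$.

Let $P(R)$ be the space of pairs consisting of an $\E_2$-algebra $B$ over $R$ and a $B$-algebra $A$, with an identification of the reduction with $(B_0,A_0)$. For any such pair, the map $B\to\cen(A)$ of (Z1) becomes an equivalence after $-\otimes_Rk$, so it is an equivalence. The projection $P(R)\to\Def_{A_0}(R)$ is therefore an equivalence, with inverse $A\mapsto(\cen(A),A)$. It remains to study the fibers of $P(R)\to\Def_{B_0}(R)$.

Fix $B$. For a thickening $R'$ of $k$ under $R$, let $F(R')$ be the space of $(B\otimes_RR')$-algebras lifting the $B_0$-algebra $A_0$. The fiber over $B$ is $F(R)$, and $F(k)$ is a point. In \eqref{e:fib}, the map $R\to k\oplus I[1]$ factors through $k$. The last term of \eqref{e:fib} thus classifies deformations of $A_0$ inside $\LMod_{B_0}$, and \eqref{e:der} applies to it.

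Under Proposition \ref{p:D}, the free bimodule corresponds to $D$. This gives a fiber sequence
\[
\Hom_D(A_0,A_0\otimes I)\to A_0\otimes I\to\Hom_{\mathcal B}(L,A_0\otimes I).
\]
In the ungraded case, Lemma \ref{l:ext} shows that the third term has no cohomology in positive degrees. So $F(k\oplus I[1])$ is connected and simply connected. By \eqref{e:fib} and induction on the nilpotency order of $\m$, the space $F(R)$ is nonempty and connected. In the graded case, the weight zero part of the third term vanishes. So $F(k\oplus I[1])$ is contractible, and by the same induction so is $F(R)$.
\end{proof}

\section{The Galois action}\label{s:action}

From now on $A_0=k[x_1,\dots,x_d]$. We recall how $\GT_p$ acts on $\E_2$-algebras, and show that it fixes $B_0$. Theorem \ref{t:center} then transfers the action to associative algebras.

\subsection{Twisting $\E_2$-algebras}

Let $K$ be $\Z_p$ or $\Q_p$, and let all base rings be $K$-algebras. An $\E_2$-algebra is the same as an algebra over the $K$-linear operad $C_*(\E_2;K)$; see \cite{Hau} for algebras over enriched operads. Let $g$ be a homotopy automorphism of this operad which is trivial on $H_0$. It acts on $H_1(\E_2(2);K)$ by a unit $\chi(g)$.

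\begin{definition}
The \textbf{twist} $B^g$ of an $\E_2$-algebra $B$ is its restriction along $g$.
\end{definition}

Twisting preserves the underlying complex, and it commutes with base change and with forgetting gradings. It preserves the product on cohomology and multiplies the bracket by $\chi(g)$. Homotopic automorphisms give naturally equivalent twists, by an equivalence which is the identity on cohomology.

The group $\GT_p$ provides such automorphisms \cite{Ho2,BH}. It is the group of automorphisms, fixing objects, of the pro-$p$ completion of the operad of parenthesized braids. We include arity $0$, which acts by deleting strands. Continuous $\Z_p$-chains on the nerve of this completion form a dg operad with a $\GT_p$-action. Since pure braid groups are $p$-good, this dg operad is quasi-isomorphic to $C_*(\E_2;\Z_p)$.

There is a homomorphism $\Gal\to\GT_p$ along which $\chi$ restricts to the cyclotomic character. Its kernel is the kernel of the outer action on the pro-$p$ fundamental group of $\mathbb P^1_{\bar\Q}-\{0,1,\infty\}$. It sends complex conjugation to the automorphism which takes a braid to its mirror image \cite{Dr,Ih}.

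\subsection{Rigidity of the center of a polynomial ring}

We borrow the following name from N. Markarian \cite{Ma}.

\begin{definition}
A \textbf{Weyl $\E_2$-algebra} is a graded $\E_2$-algebra $B$ over $k$ with an identification $H^*(B)=T$ of bigraded rings under which $[\xi_i,x_j]=\delta_{ij}$.
\end{definition}

\begin{theorem}\label{t:weyl}
Let $k$ be any commutative ring and let $B$ be a Weyl $\E_2$-algebra. There is a graded equivalence $B\to B_0$ which is the identity on $H^0=k[x_1,\dots,x_d]$, and it is unique up to homotopy. It induces the identity of $T$.
\end{theorem}

The proof is suggested by B. Keller's theorem that Koszul dual algebras have the same Hochschild complex \cite{Ke}.

\begin{proof}
Since $B$ has no negative cohomology, its connective cover is the ring $H=H^0(B)$. Connective covers are lax symmetric monoidal, so $H\to B$ is an $\E_2$-map. The grading provides an augmentation $H\to k$, and by (Z1)
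\[
E(B)=B\otimes_Hk
\]
is a $B$-algebra. This gives an $\E_2$-map
\[
\rho_B:B\to\cen(E(B)),
\]
which is natural for graded equivalences in $B$.

We first identify $E(B)$. As $H^*(B)$ is free over $H$, the unit $B\to E(B)$ induces the projection $T\to\Lambda(\xi_1,\dots,\xi_d)$ on cohomology rings. Call a graded complex \emph{pure} if each of its components of total weight $-i$ is a free module placed in degree $i$. Pure complexes are closed under tensor products, and their mapping spaces are discrete. So a pure algebra is determined by its cohomology ring, and a map between pure algebras is determined up to homotopy by its effect on cohomology. The algebra $E(B)$ is pure, so it is the exterior algebra $E=\Lambda(\xi_1,\dots,\xi_d)$.

Next we show that $\rho_B$ is an equivalence. With $\eta_i=\xi_i\otimes1-1\otimes\xi_i$ we have $E^e=E\otimes\Lambda(\eta_1,\dots,\eta_d)$. By (Z2),
\[
H^*\cen(E)=E\otimes\mathrm{Ext}_{\Lambda(\eta)}(k,k)=E\otimes k[x'_1,\dots,x'_d],
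\]
with $x_i'$ of degree $0$ and total weight $1$. The source and target of $H^*(\rho_B)$ are thus both of the form $\Sym(V)\otimes\Lambda(W)$. Here $V$ is the part of degree $0$ and total weight $1$, $W$ is the part of degree $1$ and total weight $-1$, and both are free of rank $d$. The identity
\[
[\rho_B\xi_i,\rho_Bx_j]=\delta_{ij}
\]
writes the unit matrix as a product of three square matrices. They are the matrices of $\rho_B$ on $W$, of the bracket $W\otimes V\to k$ in the target, and of $\rho_B$ on $V$. All three are therefore invertible, and $\rho_B$ is an equivalence.

By \eqref{e:T}, all of this applies to $B_0$ as well. The composite
\[
B\xrightarrow{\rho_B}\cen(E)\xrightarrow{\rho_{B_0}^{-1}}B_0
\]
commutes with the maps to $E$, so it fixes the $\xi_i$. It preserves the bracket, so it also fixes the $x_j$.

Conversely, let $f:B\to B_0$ be a graded equivalence fixing the $x_j$. It fixes the $\xi_i$, again because it preserves the bracket. So $E(f)$ is homotopic to the identity of $E$, and naturality gives $f\simeq\rho_{B_0}^{-1}\rho_B$.
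\end{proof}

\subsection{The action on deformations}

The twist $B_0^g$ is a Weyl $\E_2$-algebra with generators $x_i$ and $\chi(g)^{-1}\xi_i$. Theorem \ref{t:weyl} gives a graded equivalence
\[
\theta_g:B_0^g\to B_0
\]
which is the identity on $H^0$. By uniqueness, $\theta_h\circ(\theta_g)^h\simeq\theta_{gh}$. For the same reason, $\theta_g$ is compatible with homotopies of $g$, with change of $k$, and with the passage from $\Z^d$-gradings to $\Z$-gradings. Forgetting the grading, we also obtain $\theta_g$ in the ungraded case.

\begin{theorem}\label{t:action}
Let $R$ be a thickening of $k$ over $\Z_p$. In both the ungraded and the graded case, there is a unique right action $A\mapsto A^g$ of $\GT_p$ on $\pi_0\Def_{A_0}(R)$ such that
\[
\cen(A)^g\simeq\cen(A^g)
\]
by an equivalence reducing to $\theta_g$. The action is natural in the pair $R\to k$ and commutes with forgetting gradings.
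\end{theorem}

\begin{proof}
A deformation $(B,u:B\otimes_Rk\simeq B_0)$ gives a new deformation $(B^g,\theta_g\circ u^g)$. By the properties of $\theta_g$, this is a right action on $\pi_0\Def_{B_0}(R)$ with the stated compatibilities. We transport it along the bijection of Theorem \ref{t:center}.
\end{proof}

The same definition applies to any homotopy automorphism $g$ as above, and the class of $A^g$ depends only on the homotopy class of $g$. By construction there is an isomorphism of Hochschild cohomology rings
\begin{equation}\label{e:HH}
\Theta:\mathrm{HH}^*(A)\to\mathrm{HH}^*(A^g)\qquad\text{with}\qquad[\Theta a,\Theta b]=\chi(g)\,\Theta[a,b].
\end{equation}

\subsection{Examples}

Suppose that $R$ is an ordinary ring and that $t\in\m$ has annihilator $tR$. Put $\bar R=R/t$ and $\bar A=A/t$. The ordinary center of $\bar A$ has the Poisson bracket $\{z,z'\}=t^{-1}(\tilde z\tilde z'-\tilde z'\tilde z)$, where tildes denote lifts to $A$. The Bockstein $\beta:\mathrm{HH}^0(\bar A)\to\mathrm{HH}^1(\bar A)$ sends $z$ to the derivation $\pm t^{-1}\mathrm{ad}(\tilde z)$. Whenever the formula in (Z3) holds for these classes, we get $\{z,z'\}=\pm[\beta z,z']$. The isomorphism \eqref{e:HH} for $\bar A$ comes from an equivalence of complexes over $R$, so it commutes with $\beta$. Therefore
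\begin{equation}\label{e:poisson}
\{\Theta z,\Theta z'\}=\chi(g)\,\Theta\{z,z'\}.
\end{equation}

We use this only when $\bar A$ and $\bar A^g$ are polynomial rings or quantum planes with $q^n=1$. The classes involved are then linear combinations of classes defined over $\Z$ or $\Z[q]/(q^n-1)$. These rings embed into products of fields of characteristic 0, so the formula in (Z3) holds by base change.

\begin{proposition}\label{p:examples}
If $A$ is the deformation over $k[\epsilon]/\epsilon^2$ given by a bivector $\pi$, then $A^g$ is given by $\chi(g)\pi$. If $g$ is complex conjugation, then $A^g\simeq A^{\mathrm{op}}$ for every deformation $A$.
\end{proposition}

\begin{proof}
The first claim is \eqref{e:poisson} with $t=\epsilon$, since $\theta_g$ is the identity on $H^0$.

For the second, $A\mapsto A^{\mathrm{op}}$ is a symmetric monoidal autoequivalence of the $\infty$-category of algebras. Hence $\cen(A^{\mathrm{op}})$ is obtained from $\cen(A)$ by reversing the inner multiplication. Under Dunn additivity, this is the twist by a reflection of the plane. Complex conjugation also acts by a reflection, and any two reflections are homotopic as automorphisms of the little disks operad. The resulting equivalence $\cen(A)^g\simeq\cen(A^{\mathrm{op}})$ reduces to a graded equivalence $B_0^g\simeq B_0$ which is the identity on $H^0$. By Theorem \ref{t:weyl}, this is $\theta_g$.
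\end{proof}

\begin{proposition}\label{p:plane}
Let $R$ be an Artin local ring of residue characteristic $p$, and let $q\in1+\m$. Then $(A_q)^g\cong A_{q^{\chi(g)}}$.
\end{proposition}

\begin{proof}
Each weight space of a $\Z^2$-graded deformation of $k[x,y]$ over $R$ is free of rank one. Such a deformation is therefore $A_{q'}$ for a unique $q'\in1+\m$. Apply the action over all finite quotients of $\mathcal O=\Z_p[[q-1]]$. By naturality, there is a single $\varphi\in\mathcal O$ such that $(A_q)^g\cong A_{\varphi(q)}$ for all $R$ and $q$. Write $\chi=\chi(g)$.

Let $n$ be a power of $p$, put $t=q^n-1$, and take $R=\mathcal O/(p^M,t^2)$. The element $x^n$ is central in $\bar A_q$. By \eqref{e:HH}, the center of $\bar A_\varphi$ in weight $(n,0)$ is isomorphic to $\bar R$. It is also the annihilator of $\varphi^n-1$ in the finite ring $\bar R$, so $\varphi^n=1$ in $\bar R$. As this holds for all $M$, we have $\varphi^n=1+ct$ with $c\in\mathcal O$.

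In $A_q$ we have $y^nx^n=q^{n^2}x^ny^n$. So $\{y^n,x^n\}$ equals $n\,x^ny^n$ in $\bar A_q$ and $nc\,x^ny^n$ in $\bar A_\varphi$. The map $\Theta$ multiplies $x^n$ and $y^n$ by units, which cancel in \eqref{e:poisson}. We obtain $nc=n\chi$ in $\bar R$ for all $M$. Since $\mathcal O/t$ is a finite free $\Z_p$-module, $c\equiv\chi$ modulo $t$.

It follows that $u=\varphi q^{-\chi}$ satisfies $u^n\equiv1$ modulo $t^2$. Differentiating gives $nu^{n-1}u'\in t\mathcal O$, and hence $u'\in t\mathcal O$. The ideals $(q^n-1)$ have zero intersection as $n$ runs through the powers of $p$. So $u$ is constant, and the case $n=1$ shows that $u=1$.
\end{proof}

\section{The graph complex and faithfulness}\label{s:faithful}

The examples above see only the character $\chi$. To detect the rest of $\GT_p$, we compute the action over $\Q_p$ and then descend to finite rings. In this section all deformations are graded by $\Z$.

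\subsection{Quantization through the center}

Let $k=\Q_p$, and let $R$ be a finite-dimensional thickening. Fix a Drinfeld associator. It identifies $C_*(\E_2;\Q_p)$ with the operad $\Ger$ of unital Gerstenhaber algebras \cite{Fr}. The Gerstenhaber algebra $T$ becomes a Weyl $\E_2$-algebra, and we identify it with $B_0$ by Theorem \ref{t:weyl}.

Let $\MC(R)$ be the Maurer--Cartan space of $\m\otimes\mathfrak t[1]$. Its points are the elements $S\in\m\otimes\mathfrak t$ of degree $2$ with $dS+\frac12[S,S]=0$, and its components are their gauge classes. Such an element defines a dg Gerstenhaber algebra
\[
T_S=(R\otimes T,\ d_S),\qquad d_S=d+[S,-].
\]
Since $\mathfrak t[1]$ acts on $T$ by derivations, $S\mapsto T_S$ is a morphism of formal moduli problems $\MC\to\Def_{B_0}$; see \cite{Hi} and \cite[Section 2]{DAGX}. The next proposition is a form of the Kontsevich--Tamarkin theorem.

\begin{proposition}\label{p:Q}
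This morphism is an equivalence. Hence there is a bijection $Q:\pi_0\MC(R)\to\pi_0\Def_{A_0}(R)$ characterized by $\cen(Q(S))\simeq T_S$.
\end{proposition}

\begin{proof}
Both sides satisfy \eqref{e:fib}, so it suffices to treat $R=k\oplus k[n]$. By Theorem \ref{t:center} and \eqref{e:tangent}, the $i$th homotopy groups of both sides are isomorphic to the finite-dimensional space $\mathfrak t^{2+n-i}$. It is thus enough to show that the linear map between them is injective. Taking loops reduces this to $\pi_0$ for all $n$, and to $\pi_1$ for $n=0$. A class $v\in\mathfrak t$ is then sent to a deformation with Bockstein $\pm[v,-]$, or to an automorphism acting on cohomology by $1+\epsilon[v,-]$. Since $v$ has positive degree, it is determined by the brackets $[v,x_j]$.
\end{proof}

\subsection{Comparison with Kontsevich's flows}

We recall some constructions from \cite{Wi1}. A graph with $n$ numbered vertices and ordered edges acts on $T^{\otimes n}$. An edge joining $u$ and $v$ acts by the odd operator
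\[
P_{uv}=\sum_i\left(\frac{\partial}{\partial\xi_i^{(u)}}\frac{\partial}{\partial x_i^{(v)}}+\frac{\partial}{\partial\xi_i^{(v)}}\frac{\partial}{\partial x_i^{(u)}}\right),
\]
where the superscript indicates the tensor factor. The factors are then multiplied together. A single edge gives the bracket, in the sign convention in which it is graded symmetric.

The graph complex $\GC$ consists of series of connected graphs with unnumbered vertices of valence at least $3$, no tadpoles, and odd edges. A cocycle of degree $0$ is a sum $\gamma=\sum\gamma_N$ of cocycles with $N$ vertices and $2N-2$ edges. It defines a flow
\[
\dot S=\gamma(S):=\sum_N\tfrac1{N!}\gamma_N(S,\dots,S)
\]
on Maurer--Cartan elements. We write $e^\gamma S$ for its value at time one.

The operad $\Graphs$ consists of graphs with numbered external and unnumbered internal vertices. It receives a quasi-isomorphism from the non-unital Gerstenhaber operad, and it acts on $T_S$ by placing $S$ at the internal vertices. A cocycle $\gamma$ of degree $0$ acts on $\Graphs$ by the derivation
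\[
\delta_\gamma\Gamma=\Gamma\bullet\gamma+\sum_i\Gamma\circ_i\gamma'-\gamma'\circ\Gamma .
\]
Here $\Gamma\bullet\gamma$ inserts $\gamma$ at the internal vertices, and $\gamma'$ is $\gamma$ with one vertex made external. Thus $\gamma'$ acts on $T_S$ as the derivative of $\gamma(-)$ at $S$. We use the following result.

\begin{theorem}[Tamarkin \cite{Ta2}, Willwacher {\cite[Theorems 1.1--1.3]{Wi1}}]\label{t:TW}
Over a field of characteristic 0, the pro-unipotent group $\GT_1$ embeds into the group of homotopy classes of automorphisms of the non-unital chain operad of $\E_2$. Each of its elements is represented on $\Graphs$ by $\exp(\delta_\gamma)$ for a cocycle $\gamma$ of degree $0$. Cohomologous cocycles give homotopic automorphisms.
\end{theorem}

A free pro-$p$ group of finite rank embeds into its Malcev completion over $\Q_p$. This gives an embedding $\GT_p\subset\GT(\Q_p)$, compatible with the actions on $C_*(\E_2;\Q_p)$; compare \cite[Section 8]{Ho2}. So every $g\in\GT_p$ with $\chi(g)=1$ is represented by a cocycle $\gamma$, and $\gamma$ is not exact unless $g=1$.

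\begin{theorem}\label{t:compare}
If $g$ is represented by $\gamma$, then $Q(S)^g\simeq Q(e^\gamma S)$ for all $S\in\MC(R)$.
\end{theorem}

\begin{proof}
Let $S_s$ be the flow starting at $S$. Let $U_s$ be the $R$-linear automorphism of $R\otimes T$ with $U_0=1$ and $\dot U_s=\gamma'(S_s)U_s$. Both are polynomial in $s$ because $\m$ is nilpotent. The map $U_s$ is the derivative of the flow, so it intertwines $d_S$ and $d_{S_s}$.

Write $\Gamma(S)$ for the action of $\Gamma\in\Graphs(n)$ on $T_S$. The product rule gives
\[
\frac d{ds}\Bigl(U_s^{-1}\circ\Gamma(S_s)\circ U_s^{\otimes n}\Bigr)=U_s^{-1}\circ(\delta_\gamma\Gamma)(S_s)\circ U_s^{\otimes n}.
\]
By Taylor's formula, $U_1^{-1}\circ\Gamma(S_1)\circ U_1^{\otimes n}=(\exp(\delta_\gamma)\Gamma)(S)$. Thus $U_1$ is an equivalence $(T_S)^g\to T_{e^\gamma S}$ of non-unital $\E_2$-algebras. A non-unital equivalence between unital algebras lifts to a unital one \cite[Theorem 5.4.4.5]{HA}. Since $U_1\equiv1$ modulo $\m$, the reduction of this equivalence is the identity on cohomology, so it is $\theta_g$ by Theorem \ref{t:weyl}. The claim now follows from the definitions of $Q$ and of the action.
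\end{proof}

\begin{remark}
Suppose that $Q(S)$ comes from a deformation over a thickening of $\Z_p$. By naturality of the action, $Q(e^\gamma S)$ then comes from the same thickening. So the flows attached to elements of $\GT_p$ preserve integrality of the quantization, although both the flows and $Q$ are defined with denominators.
\end{remark}

\subsection{Detecting graph cocycles}

We now show that every nontrivial flow moves some gauge class. We need the base ring to lie in non-positive degrees and the Maurer--Cartan element to have weight zero.

\begin{proposition}\label{p:detect}
Let $\gamma\in\GC$ be a cocycle of degree $0$ whose first nonzero term $\gamma_N$ is not exact. There are an integer $d\ge2$, a finite-dimensional thickening $R$ of $\Q_p$, and $S\in\MC(R)$ such that $e^\gamma S$ is not gauge equivalent to $S$.
\end{proposition}

Put $e=2N-2$. Let $\mathfrak h$ be the span of the monomials of polynomial degree at least $3$ in $x_1,\dots,x_e,\xi_1,\dots,\xi_e$. It is closed under the bracket, and its Chevalley--Eilenberg chains are the graded symmetric powers $\Sym^n\mathfrak h$. The following lemma is a version of Kontsevich's relation between graphs and Hamiltonian vector fields \cite{Ko1,CV}.

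\begin{lemma}\label{l:cycle}
The scalar cochain $(f_1,\dots,f_N)\mapsto\gamma_N(f_1,\dots,f_N)|_{x=\xi=0}$ on $\mathfrak h$ is not a Chevalley--Eilenberg coboundary.
\end{lemma}

\begin{proof}
The complex $\GC$ is dual to the complex spanned by the same graphs with differential $\partial\Gamma=\sum_a(-1)^{a-1}\Gamma/a$, where $\Gamma/a$ contracts the $a$th edge. The pairing counts isomorphisms with signs. As $\gamma_N$ is not exact, it pairs nontrivially with a cycle $z$ having $N$ vertices and $e$ edges.

Let $\Gamma$ have $n$ vertices and $m\le e$ edges, the $a$th of which joins $u_a$ and $v_a$. Define $c(\Gamma)\in\Sym^n\mathfrak h$ as the image of
\[
\sum_{i:\{1,\dots,m\}\hookrightarrow\{1,\dots,e\}}\ \prod_{a=1}^m\Bigl(\xi_{i(a)}^{(u_a)}x_{i(a)}^{(v_a)}+\xi_{i(a)}^{(v_a)}x_{i(a)}^{(u_a)}\Bigr)\in\mathfrak h^{\otimes n}.
\]
The $m$ factors are odd, so $c(\Gamma)$ is alternating in the edges.

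Each index $i(a)$ occurs in only one factor of the product. Hence $P_{uv}$ acts by deleting the factor of an edge $a$ joining $u$ and $v$, with coefficient $2(-1)^{a-1}$. The Chevalley--Eilenberg boundary is the sum over pairs $\{u,v\}$ of $P_{uv}$ followed by multiplication of the tensor factors $u$ and $v$. The deleted index can take $e-m+1$ values, so
\[
\partial c(\Gamma)=2(e-m+1)\,c(\partial\Gamma).
\]
In particular $c(z)$ is a cycle. The same description of $P_{uv}$ shows that the value of our cochain on $c(z)$ is a nonzero multiple of the pairing of $\gamma_N$ with $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:detect}]
Put $r=4N-8$. We use the $d=e+2r+1$ variables $x_1,\dots,x_e,y_1,\dots,y_{2r},t$, with odd partners $\xi_i$, $\eta_j$, $\tau$. Let $\omega=\sum_{j=1}^r\eta_{2j-1}\eta_{2j}$, so that $\omega^r\ne0$ and $\omega^{r+1}=0$.

For a monomial $f\in\mathfrak h$ of polynomial degree $\ell+2$ and weight $w$, set
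\[
\psi(f)=\omega^{2\ell}\,t^{4\ell-w}f .
\]
The exponent of $t$ is positive because $\ell\ge1$ and $w\le\ell+2$. Both $\ell$ and $w$ are additive under the bracket, and $\psi(f)$ involves neither $y$ nor $\tau$. So $\psi$ preserves parity and brackets. Its image $\mathfrak l$ is a finite-dimensional graded Lie subalgebra of $\mathfrak t$, lying in degrees at least $4$.

Let $R$ be the Chevalley--Eilenberg cochain algebra of $\mathfrak l$, truncated by $\m^{N+1}=0$. An element of $\mathfrak l$ of degree $j$ is dual to a generator of degree $2-j<0$, so $R$ is a thickening. Let $S\in\m\otimes\mathfrak l$ be the tautological Maurer--Cartan element. Then
\[
e^\gamma S-S=\tfrac1{N!}\gamma_N(S,\dots,S)\in\m^N\otimes T .
\]
Suppose that $e^\gamma S$ is the gauge transform of $S$ by $X$. This means that
\[
e^\gamma S-S=-\frac{e^{\mathrm{ad}X}-1}{\mathrm{ad}X}\,d_SX .
\]
The operator on the right is invertible and is the identity on $\m^N\otimes T$. Hence $e^\gamma S-S=-d_SX$.

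Now set $x=\xi=0$. Elements of $\mathfrak l$ vanish there to order at least $3$, so this kills $[S,X]$. We conclude that $\gamma_N|_{x=\xi=0}$ is a coboundary on $\mathfrak l$, with coefficients in the trivial module $k[y,t,\eta,\tau]$.

Finally, pull back along $\psi$. If $\gamma_N(f_1,\dots,f_N)$ has a nonzero constant term for monomials $f_v$, then together they contain $e$ letters $x$ and $e$ letters $\xi$. In that case $\sum w_v=0$ and $\sum\ell_v=2e-2N=r/2$. Therefore
\[
\gamma_N(\psi f_1,\dots,\psi f_N)|_{x=\xi=0}=\omega^rt^{2r}\cdot\gamma_N(f_1,\dots,f_N)|_{x=\xi=0}.
\]
Applying a linear functional which is $1$ on $\omega^rt^{2r}$ contradicts Lemma \ref{l:cycle}.
\end{proof}

\subsection{Descent to finite rings}

\begin{theorem}\label{t:faithful}
Let $g\in\GT_p$. Suppose that $A^g\simeq A$ as graded $R$-algebras for every $d$, every finite thickening $R$ of $\F_p$, and every graded deformation $A$ of $\F_p[x_1,\dots,x_d]$ over $R$. Then $g=1$.
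\end{theorem}

Call a thickening of $\Z_p$ a \textbf{lattice} if it is a $\Z_p$-algebra which is finite free as a module. We need two lemmas to pass between $\Q_p$, lattices, and finite rings.

\begin{lemma}\label{l:lattice}
Every graded deformation over a finite-dimensional thickening $\Q_p\oplus\m$ comes by base change from a lattice.
\end{lemma}

\begin{proof}
Since $\m$ is nilpotent, it is the filtered union of its non-unital dg $\Z_p$-subalgebras $\mathfrak n$ which are finitely generated as modules. We show that
\[
\mathrm{colim}_{\mathfrak n}\Def_{\Z_p[x]}(\Z_p\oplus\mathfrak n)\to\Def_{\Q_p[x]}(\Q_p\oplus\m)
\]
is an equivalence. If $\m^2=0$, this follows from \eqref{e:tangent}. In general, let $I$ be the last nonzero power of $\m$. Apply \eqref{e:fib} to the ideals $I$ and $\mathfrak n\cap I$. The algebras $\mathfrak n/(\mathfrak n\cap I)$ are cofinal in the corresponding system for $\m/I$, and filtered colimits preserve fiber sequences. The claim follows by induction on the nilpotency order.
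\end{proof}

\begin{lemma}\label{l:compact}
Let $A$ and $A'$ be graded deformations over a lattice $R$. If they are equivalent as graded algebras over $R/p^M$ for all $M$, then they are equivalent as graded algebras over $R$.
\end{lemma}

\begin{proof}
Lifting a homogeneous basis identifies both $A$ and $A'$ with $R\otimes A_0$ as graded $R$-modules. Their parts of weight zero are $R$. So the two algebras are given by $A_\infty$-structures on $R\otimes A_0^+$, where $A_0^+$ is the part of positive weight. An equivalence, over $R$ or over $R/p^M$, is represented by an $A_\infty$-morphism $(f_n)$ such that $f_1$ is invertible modulo $(p,\m)$.

The families of maps $f_n:(A_0^+)^{\otimes n}\to R\otimes A_0^+$ of degree $1-n$ and weight $0$ form a product of finite free $\Z_p$-modules. This space is compact. Each coefficient of the morphism equations involves only finitely many coordinates. So the families which define an equivalence modulo $p^M$ form a closed subset. These subsets are nonempty and decrease with $M$. A point of their intersection is an equivalence over $R$.
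\end{proof}

\begin{proof}[Proof of Theorem \ref{t:faithful}]
If $R$ is a lattice, then $R/p^M$ is a finite thickening of $\F_p$. By Lemma \ref{l:compact} and naturality of the action, $A^g\simeq A$ as graded algebras for every deformation $A$ over a lattice.

We first control the reduction of such an equivalence. Let $d\ge2$, let $W$ be the dual of the module $\mathfrak t^2$ of quadratic bivectors, placed in degree $0$, and let $A_W$ be the universal first order deformation over $\Z_p\oplus W$. An equivalence $A_W^g\simeq A_W$ reduces to some $h\in\mathrm{GL}_d(\Z_p)$. By Proposition \ref{p:examples}, $h$ takes $\chi(g)\pi$ to $\pi$ for every $\pi\in\mathfrak t^2$. The elements of $\mathrm{GL}_d(\Q_p)$ acting by scalars on quadratic bivectors form a normal subgroup which does not contain $\mathrm{SL}_d(\Q_p)$. So $h$ is a scalar matrix. Scalar matrices act trivially in weight $0$, and therefore $\chi(g)=1$.

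Suppose now that $g\ne1$. By Theorem \ref{t:TW}, $g$ is represented by a non-exact cocycle $\gamma$. After discarding its exact homogeneous terms, we can apply Proposition \ref{p:detect}. Together with Proposition \ref{p:Q} and Theorem \ref{t:compare}, it gives a deformation $Q(S)$ over a thickening of $\Q_p$ which is not equivalent to $Q(S)^g$ as a deformation. By Lemma \ref{l:lattice}, $Q(S)$ comes from a deformation $A_1$ over a lattice $R_1$.

Glue $A_1$ and $A_W$ to a deformation $A$ over the lattice $R_1\times_{\Z_p}(\Z_p\oplus W)$, and choose an equivalence $A^g\simeq A$ of graded algebras. Restricting to $\Z_p\oplus W$ shows that its reduction is a scalar matrix. Every scalar lifts to an automorphism of $A$, because $A$ is graded. We may therefore assume that the reduction is the identity, so that $A^g\simeq A$ as deformations. Base change then gives $Q(S)^g\simeq Q(S)$ as deformations, which is a contradiction.
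\end{proof}

\begin{thebibliography}{DAGX}
\bibitem[AI]{AI} G. Anderson and Y. Ihara. Pro-$l$ branched coverings of $\mathbf P^1$ and higher circular $l$-units. \emph{Ann. of Math.} 128, 1988.
\bibitem[BH]{BH} P. Boavida de Brito and G. Horel. On the formality of the little disks operad in positive characteristic. arXiv:1903.09191.
\bibitem[CV]{CV} J. Conant and K. Vogtmann. On a theorem of Kontsevich. \emph{Algebr. Geom. Topol.} 3, 2003.
\bibitem[DAGX]{DAGX} J. Lurie. \emph{Derived Algebraic Geometry X: Formal Moduli Problems}. 2011.
\bibitem[DG]{DG} W. Dwyer and J. Greenlees. Complete modules and torsion modules. \emph{Amer. J. Math.} 124, 2002.
\bibitem[DP]{DP} V. Dolgushev and B. Paljug. Tamarkin's construction is equivariant with respect to the action of the Grothendieck--Teichmueller group. arXiv:1402.7356.
\bibitem[Dr]{Dr} V. Drinfeld. On quasitriangular quasi-Hopf algebras and a group closely connected with $\Gal$. \emph{Leningrad Math. J.} 2, 1991.
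\bibitem[DRW]{DRW} V. Dolgushev, C. Rogers, and T. Willwacher. Kontsevich's graph complex, GRT, and the deformation complex of the sheaf of polyvector fields. \emph{Ann. of Math.} 182, 2015.
\bibitem[Fa1]{Fa1} S. Farr. \emph{Derived operadic centers in algebraic geometry and deformation quantization}. Ph.D. thesis, 2026. arXiv:2607.05455.
\bibitem[Fa2]{Fa2} S. Farr. The center is the formal internal automorphism group. arXiv:2610.31411.
\bibitem[Fr]{Fr} B. Fresse. \emph{Homotopy of Operads and Grothendieck--Teichm\"uller Groups}. Amer. Math. Soc., 2017.
\bibitem[HA]{HA} J. Lurie. \emph{Higher Algebra}. 2017.
\bibitem[Hau]{Hau} R. Haugseng. Algebras for enriched $\infty$-operads. Preprint, 2019.
\bibitem[Hi]{Hi} V. Hinich. Deformations of homotopy algebras. \emph{Comm. Algebra} 32, 2004.
\bibitem[Ho1]{Ho1} G. Horel. Profinite completion of operads and the Grothendieck--Teichm\"uller group. arXiv:1504.01605.
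\bibitem[Ho2]{Ho2} G. Horel. Automorphisms of the little disks operad with torsion coefficients. arXiv:1612.03420.
\bibitem[Ih]{Ih} Y. Ihara. Braids, Galois groups, and some arithmetic functions. In \emph{Proceedings of the ICM, Kyoto 1990}.
\bibitem[Ke]{Ke} B. Keller. Derived invariance of higher structures on the Hochschild complex. Preprint, 2003.
\bibitem[Ko1]{Ko1} M. Kontsevich. Formal (non)commutative symplectic geometry. In \emph{The Gelfand Mathematical Seminars 1990--1992}, 1993.
\bibitem[Ko2]{Ko2} M. Kontsevich. Formality conjecture. In \emph{Deformation Theory and Symplectic Geometry}, 1997.
\bibitem[Ko3]{Ko3} M. Kontsevich. Deformation quantization of Poisson manifolds. \emph{Lett. Math. Phys.} 66, 2003.
\bibitem[Ko4]{Ko4} M. Kontsevich. Operads and motives in deformation quantization. \emph{Lett. Math. Phys.} 48, 1999.
\bibitem[Ma]{Ma} N. Markarian. Weyl $n$-algebras. \emph{Comm. Math. Phys.} 350, 2017.
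\bibitem[OAI]{OAI} OpenAI. The Deligne--Drinfeld conjecture. Preprint, 2026.
\bibitem[SAG]{SAG} J. Lurie. \emph{Spectral Algebraic Geometry}. 2018.
\bibitem[Ta1]{Ta1} D. Tamarkin. Another proof of M. Kontsevich formality theorem. arXiv:math/9803025.
\bibitem[Ta2]{Ta2} D. Tamarkin. Action of the Grothendieck--Teichmueller group on the operad of Gerstenhaber algebras. arXiv:math/0202039.
\bibitem[Va]{Va} D. Vaintrob. Moduli of framed formal curves. arXiv:1910.11550.
\bibitem[Wi1]{Wi1} T. Willwacher. M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra. \emph{Invent. Math.} 200, 2015.
\bibitem[Wi2]{Wi2} T. Willwacher. The Deligne--Drinfeld conjecture after OpenAI. arXiv:2610.15592.
\end{thebibliography}

\end{document}
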